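\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H^2}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\inv}{^{-1}}
\renewcommand{\phi}{\varphi}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}

\begin{document}

\title{Orderings of braid groups beyond Thurston's construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Short and Wiest classified the left orderings of the braid group $B_n$ that
come from Thurston's action on the line. For $n\geqslant5$ we divide
\emph{all} left orderings of $B_n$ into an explicit list of types. One type
comes from the exponent sum. The others are indexed by pairs $(p,k)$ with
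$2\leqslant p\leqslant\infty$ and $k\in\Z$, and are modelled on a hyperbolic
sphere with $n$ cone points of order $p$. Thurston's orderings have type
$(\infty,0)$. Every type occurs, and the type can be read off from two
translation numbers. The type determines the action on the line up to
semiconjugacy unless $p$ is finite, in which case it contains continuum many
semiconjugacy classes.
\end{abstract}

\keywords{braid group, orderable group, action on the line, orbifold}
\subjclass[2020]{20F36, 20F60, 37E10, 57M60}
\maketitle

Thurston's action of the braid group $B_n$ on the line attaches a possibly
partial left ordering to every point, and Short and Wiest \cite{SW} classified
the orderings so obtained. This leaves the question of what other left
orderings there are. The closest result known to us is due to Ba, Clay and
Ghaswala \cite{BCG}: an ordering in which the full twist on $n-1$ strands is
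not cofinal has the same translation numbers as Thurston's orderings. Here we
make no assumption on the ordering. Thurston's construction can be varied by
replacing the cusps with cone points of order $p$, and by multiplying every
Artin generator by the $k$th power of the full twist. We prove that, for
$n\geqslant5$, every left ordering of $B_n$ is modelled either on the exponent
sum or on exactly one of these variants. For $p=\infty$ the model describes
the action of the whole group up to semiconjugacy. For finite $p$ it describes
the action of $B_{n-1}$ and of the centre, and we show that the action of the
whole group can then be deformed.

Section 1 collects background and earlier results. Section 2 constructs the
models, and section 3 defines the types and states the theorems. Section 4
gives a criterion for recognising Thurston's action, which section 5 applies
to subgroups of $B_n$ in order to prove the classification. The deformations
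are constructed in section 6.

\section{Orderable groups and actions on the line}

We write $\sigma_1,\dots,\sigma_{n-1}$ for the Artin generators, $e\colon
B_n\to\Z$ for the exponent sum, and
$B_r=\langle\sigma_1,\dots,\sigma_{r-1}\rangle$. The commutator subgroup
$B_r'$ is the kernel of $e$ on $B_r$. The full twist $\Delta_r^2$ of $B_r$ is
denoted by $T_r$, and we put $z=T_n$ and $\delta=\sigma_1\cdots\sigma_{n-1}$.
Since $T_{r+1}T_r\inv=\sigma_r\cdots\sigma_2\sigma_1^2\sigma_2\cdots\sigma_r$,
we have $T_{r+2}T_{r+1}\inv=\sigma_{r+1}T_{r+1}T_r\inv\sigma_{r+1}$, that is,
\begin{equation}\label{rel}
(\sigma_{r+1}T_{r+1})^2=T_{r+2}T_r .
\end{equation}
All actions are by orientation preserving homeomorphisms. A \emph{fixed point}
of a group is a point fixed by all of its elements.

\begin{definition}
If $G$ acts on a line, a point $x$ \emph{induces} the partial left ordering in
which $g<h$ when $gx<hx$. A left ordering \emph{refines} a partial one if it
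contains all of its inequalities. Two actions of $G$ on lines, both without
fixed point, are \emph{semiconjugate} if there is a monotone equivariant map
from one line to the other. We allow this map to be non-increasing.
\end{definition}

Semiconjugacy is an equivalence relation. For this and for the standard parts
of the following remarks, see \cite{DNR,Gh}.

\begin{remarks}\label{rem}
(1) Every left ordering of $B_n$ is induced by a point in an action without
fixed point, its \emph{dynamical realisation}. Conversely, the partial
ordering induced by a point can be refined to a left ordering by choosing a
left ordering of the stabiliser.

(2) Suppose that points $x$ and $y$, in two actions without fixed point,
induce the same partial ordering. Then $u\mapsto\sup\{gy\mid gx\leqslant u\}$
is a non-decreasing equivariant map which sends $x$ to $y$.

(3) Let $B_n$ act without fixed point. The group is generated by $\delta$ and
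$\sigma_1\delta$, which are roots of $z$, so $z$ has no fixed point either. In
a coordinate with $z(x)=x+1$ we define the \emph{translation number}
$\tau(g)=\lim_j g^j(x)/j$. It is invariant under conjugacy and semiconjugacy,
additive on commuting elements, and continuous in the homeomorphism $g$. It
vanishes exactly when $g$ has a fixed point. In particular,
$\sigma_i\sigma_j\inv$ has a fixed point if $|i-j|\geqslant2$.

If a left ordering with $z>1$ refines the partial ordering induced by a point,
then $\tau(g)=\lim_j\frac1j\max\{a\mid z^a\leqslant g^j\}$. If $z<1$, the same
holds for the reverse ordering. Thus $\tau$ is an invariant of the ordering,
and conjugate orderings have the same $\tau$.

(4) In the situation of (3) every fixed point set is invariant under $z$. So a
subgroup has a fixed point if and only if its orbits are bounded. If a
subgroup $K$ has a fixed point, and an element $g$ normalising $K$ has one
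too, then they have a common fixed point, namely $\lim_j g^jx$ for any
$x\in\Fix K$.
\end{remarks}

We recall four earlier results. Our classification uses only the first.

(1) Call an element of $B_r$ \emph{$\sigma$-positive} if it is a product of
elements of $B_{r-1}$ and of at least one factor $\sigma_{r-1}$. Dehornoy
\cite{D,DDRW} proved that for every $g\in B_r\setminus B_{r-1}$, one of $g$
and $g\inv$ is $\sigma$-positive, and that $B_r$ is left orderable.

(2) In Thurston's action, $B_n$ acts on the interval of geodesics issuing from
a boundary point of a hyperbolic $n$-punctured disk $D_n$. We call the
possibly partial orderings induced by its points \emph{Thurston orderings}.
Short and Wiest \cite{SW} determined when two of them coincide, and counted
the conjugacy classes of the total ones of finite type. Navas and Wiest
\cite{NW} found the convex subgroups of the total Thurston orderings.

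(3) Ba, Clay and Ghaswala \cite{BCG} proved that every ordering in which
$T_{n-1}$ is not cofinal has the same function $\tau$ as Thurston's action,
and deduced a rigidity theorem up to semiconjugacy. In our terminology, this
is the characterisation of the single type $(\infty,0)$. They also noted,
following \cite{CG}, that some hypothesis is necessary.

(4) For a closed surface of genus at least two with one marked point, Mann and
Wolff \cite{MW} proved that every action of the mapping class group on the
circle has finite image or is, up to orientation, semiconjugate to the
standard one. Clay and Ghaswala \cite{CG} transferred this to left orderings.
Theorem~\ref{flex} below shows that braid groups behave very differently.

\section{Orderings of braid groups using hyperbolic orbifolds}

The construction in this section is Nielsen's classical action on the circle
at infinity, applied to an orbifold. Suppose that either $p=\infty$ and
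$n\geqslant3$, or $p\geqslant2$ is an integer and $n\geqslant5$. Cap off $D_n$
by a disk with centre $b$. Regard the punctures as cone points of order $p$,
or as cusps if $p=\infty$. The result is a hyperbolic orbifold $\bH/\Gamma$ of
finite area. Fix a lift $\tilde b\in\bH$ of $b$.

Represent a braid $g$ by a diffeomorphism which is the identity on the cap and
an isometry near the punctures. It has a unique lift $\tilde g$ to $\bH$
fixing $\tilde b$. This lift is bi-Lipschitz and normalises $\Gamma$, and it
extends to the closed disk $\bH\cup S^1$. Now lift $\tilde g$ to the universal
cover of $(\bH\cup S^1)\setminus\{\tilde b\}$, choosing the lift which is the
identity above a neighbourhood of $\tilde b$. Its restriction to the boundary
line does not change under isotopy. We obtain an action $\rho_p$ of $B_n$ on
the universal cover of $S^1$.

The braid $z$ is a Dehn twist around the cap, so it acts as a generator of the
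deck group. We identify the line with $\R$ so that $\rho_p(z)(x)=x+1$. Every
element of $\Gamma$ is the action on $S^1$ of some braid, obtained by pushing
$b$ along a loop \cite[Section 4.2]{FM}. Up to a power of $z$, the twist
$T_{n-1}$ pushes $b$ once around the last puncture. It therefore acts on $S^1$
as an elliptic element with rotation number $\pm1/p$, or as a parabolic
element if $p=\infty$.

\begin{lemma}\label{unique}
The group $\rho_p(B_n')$ acts minimally on $\R$. Suppose that $B_n'$ acts on
another line, and that $\phi,\phi'$ are non-decreasing $B_n'$-equivariant maps
from that line to $(\R,\rho_p)$. Then both maps are continuous and surjective,
and $\phi'-\phi$ is a constant integer.
\end{lemma}

\begin{proof}
Choose conjugate hyperbolic elements $\gamma,\gamma'\in\Gamma$ whose axes
cross. Choose conjugate braids $g,g'$ which act on $S^1$ as $\gamma,\gamma'$
and have fixed points on $\R$. There is a closed arc whose interior contains
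the attracting point of $\gamma$ and the repelling point of $\gamma'$, and
which avoids their other two fixed points. For large $j$, the element
$c=g^jg'^{-j}\in B_n'$ sends each lift of this arc into its own interior. So
$c$ acts on $S^1$ as a hyperbolic M\"obius transformation, and it fixes all
lifts of its two fixed points.

Conjugating by elements of $\Gamma$, we can move these two points into any
given open arc. Hence, for every open interval $U\subset\R$ and every
$a\in\R$, some element of $B_n'$ fixes a point of $U$ and moves $a$. This
would be impossible if $U$ were a component of the complement of a closed
invariant set and $a$ an end point of $U$. So the action is minimal.

The images of $\phi$ and $\phi'$ are invariant, hence dense, so these monotone
maps are continuous and surjective. The same holds for
$\psi(t)=\phi'(\min\phi\inv(t))$, which commutes with $\rho_p(B_n')$. The set
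where $\psi$ is locally constant is open, invariant and not all of $\R$, so it
is empty. Thus $\psi$ is a homeomorphism. It preserves the set of attracting
fixed points of each conjugate of $c$, and this set is a coset of $\Z$. So
$\psi(t)-t\in\Z$ for a dense set of $t$, and $\psi(t)=t+j$ for a fixed integer
$j$. Finally, if $\phi(x)=t$, then $\psi(t)\leqslant\phi'(x)\leqslant\psi(t')$
for all $t'>t$. Hence $\phi'=\phi+j$.
\end{proof}

We need the case $p=\infty$ for varying numbers of strands. We write
$\theta_r$ for the action $\rho_\infty$ of $B_r$, where $r\geqslant3$.

\begin{lemma}\label{fix}
(a) For a suitable choice of origin, $\theta_r(B_{r-1})$ fixes every integer,
the nonzero powers of $\theta_r(T_{r-1})$ fix no other point, and
$\theta_r(\sigma_{r-1})(0)$ is positive and not an integer.

(b) For finite $p$, the group $\rho_p(B_{n-2})$ has a fixed point.
\end{lemma}

\begin{proof}
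(a) The group $B_{r-1}$ is supported away from an arc joining $b$ to the last
cusp. It fixes pointwise the lift of this arc starting at $\tilde b$, and also
the further lifts to the cover of $(\bH\cup S^1)\setminus\{\tilde b\}$. We
take the end point of one of these as the origin. The second assertion holds
because $T_{r-1}$ is parabolic. If $\theta_r(\sigma_{r-1})(0)$ were an
integer, then $B_r$, and with it $\Gamma$, would fix a point of $S^1$. If it
were negative, the positive word $T_r$ could not send $0$ to $1$.

(b) The group $B_{n-2}$ is supported away from a simple loop at $b$ around the
last two cone points. This loop has at least two cone points on each side, so
it represents a hyperbolic element of $\Gamma$. Its infinite iterate lifts to
a path from $\tilde b$ to $S^1$ which does not return to $\tilde b$. We
conclude as in (a).
\end{proof}

For $k\in\Z$, the map $\mu_k(g)=gz^{k\,e(g)}$ is an endomorphism of $B_n$,
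known as a transvection (see \cite{Ca}). It sends $z$ to $z^{N_k}$, where
$$N_k=1+kn(n-1).$$
Our models are the actions $\rho_{p,k}=\rho_p\circ\mu_k$. Explicitly,
$\rho_{p,k}(g)(x)=\rho_p(g)(x)+k\,e(g)$.

\section{Main results}

Throughout this section $n\geqslant5$.

\begin{definition}\label{types}
An action of $B_n$ on the line without fixed point is

(a) of \emph{abelian type} if it is semiconjugate to the action
$g(x)=x+e(g)$;

(b) of \emph{cusp type} $(\infty,k)$, with $k\in\Z$, if it is semiconjugate to
$\rho_{\infty,k}$;

(c) of \emph{cone type} $(p,k)$, with integers $p\geqslant2$ and $k$, if there
is a monotone surjection $\phi\colon\R\to\R$ such that
$$\phi(gx)=\theta_{n-1}(g)\phi(x)+kp\,e(g)\quad(g\in B_{n-1}),\qquad
\phi(zx)=\phi(x)+pN_k .$$
The type of a left ordering is the type of its dynamical realisation.
\end{definition}

The first theorem says that this list is complete and has no repetitions.

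\begin{theorem}\label{main}
(a) Every action of $B_n$ on the line without fixed point, and hence every
left ordering of $B_n$, is of abelian, cusp or cone type.

(b) The type is unique, and is determined by $\tau(\sigma_1)$ and
$\tau(T_{n-1})$. For the abelian type, $\tau(\sigma_1)=\frac1{n(n-1)}$. For
type $(p,k)$, with the convention $1/\infty=0$,
$$\tau(\sigma_1)=\frac{k}{1+kn(n-1)},\qquad
\tau(T_{n-1})=\frac{\frac1p+k(n-1)(n-2)}{1+kn(n-1)} .$$

(c) Every type occurs. In particular, $\rho_{p,k}$ has type $(p,k)$.
\end{theorem}

This locates the orderings of \cite{SW} among all left orderings.

\begin{cor}\label{ord}
Let $<$ be a left ordering of $B_n$.

(a) The subgroup $B_{n-2}'$ is bounded. The subgroup $B_{n-1}'$ is unbounded
if and only if $<$ is of cone type.

(b) The ordering is of abelian type if and only if it, or its reverse, refines
the partial ordering by exponent sum.

(c) It is of type $(\infty,k)$ if and only if it, or its reverse, refines the
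pull-back under $\mu_k$ of a Thurston ordering.
\end{cor}

The orderings induced by points of the models are easy to tell apart. The next
statement is the analogue of the criterion for embedded geodesics of infinite
type in \cite{SW}.

\begin{theorem}\label{points}
A point $x$ of $\rho_{p,k}$ and a point $x'$ of $\rho_{p',k'}$ induce the same
partial ordering if and only if $(p,k)=(p',k')$ and $x-x'\in\Z$.
\end{theorem}

The abelian type and each cusp type consist of a single semiconjugacy class.
The last theorem shows that this fails for every cone type. So
Definition~\ref{types}(c) cannot be strengthened to a semiconjugacy of the
whole group.

\begin{theorem}\label{flex}
Let $p\geqslant2$ be finite. There is a braid $\beta$ such that, for every
$k\in\Z$, the values of $\tau(\beta)$ on the left orderings of type $(p,k)$
include a nondegenerate interval. For $k=0$ they include $[0,1]$. In
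particular, each cone type contains continuum many semiconjugacy classes of
actions.
\end{theorem}

\begin{remarks}
(1) The bound $n\geqslant5$ in Theorem~\ref{main} is sharp. Write
$B_3=\langle u,v\mid u^2=v^3\rangle$, and let $u,v$ act as conjugates of the
translations by $\frac12,\frac13$, the conjugating maps commuting with
$x\mapsto x+1$. This connected family contains $\theta_3$ and an action by
translations. So $\tau(\sigma_1)$ takes every value in $[0,\frac16]$. The
surjection $B_4\to B_3$ gives an interval of values for $B_4$ too.

(2) Theorem~\ref{main} classifies orderings by type and does not list them
individually. We do not describe the orderings of point stabilisers, nor all
the semiconjugacy classes within a cone type.
\end{remarks}

\section{Which actions are semiconjugate to Thurston's?}

In this section $B_r$ acts on a line, with $r\geqslant3$. A
\emph{comparison map} for $B_r$ is a non-decreasing $B_r'$-equivariant map
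from this line to $(\R,\theta_r)$. By Lemma~\ref{unique} such a map is
continuous and surjective, so its fibres are points or compact intervals.

\begin{lemma}\label{shift}
Let $\phi$ be a comparison map. There is an integer $m$ such that
$$\phi(gx)=\theta_r(g)\phi(x)+m\,e(g)\qquad(g\in B_r).$$
There is also a homomorphism $\nu$ to $\Z$, defined on the orientation
preserving homeomorphisms $c$ which commute with $B_r'$, such that
$\phi(cx)=\phi(x)+\nu(c)$. If $c$ has no fixed point, then $\nu(c)\neq0$. If
$\sigma_1c\inv$ has a fixed point, then $\nu(c)=m$.
\end{lemma}

\begin{proof}
Both $\theta_r(g)\inv\phi g$ and $\phi c$ are comparison maps, so they differ
from $\phi$ by integers. These integers depend homomorphically on $g$ and $c$,
and every homomorphism $B_r\to\Z$ is a multiple of $e$. If $\nu(c)=0$, then
$c$ fixes the end points of each fibre. If $\sigma_1c\inv$ fixes $x$, then
$\theta_r(\sigma_1)$ moves $\phi(x)$ by the integer $\nu(c)-m$. This integer
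is zero because $\theta_r(\sigma_1)$ fixes $\Z$ pointwise.
\end{proof}

Case (i) of the next lemma is essentially contained in \cite[Section 4]{BCG}.
Case (ii) allows us to treat actions in which the generators have no fixed
points.

\begin{lemma}\label{recog}
Suppose that either

(i) $B_{r-1}$ has a fixed point and $B_r$ has none, or

(ii) $r\geqslant4$, and $B_{r-1}'$ has a fixed point and $B_r'$ has none.

\noindent Then, for one of the two orientations of the line, there is a
comparison map. In case (i) it is $B_r$-equivariant.
\end{lemma}

\begin{proof}
Let $(G,K,s)$ be $(B_r,B_{r-1},\sigma_{r-1})$ in case (i), and
$(B_r',B_{r-1}',\sigma_{r-1}\sigma_1\inv)$ in case (ii). In both cases
$G\cap B_{r-1}=K$.

Every $\sigma$-positive element of $G$ is a product of elements of $K$ and of
at least one factor $s$. In case (i) this is the definition. In case (ii),
write $\sigma_{r-1}=s\sigma_1$ and $B_{r-1}=K\langle\sigma_1\rangle$. Since
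$\sigma_1$ normalises $K$ and commutes with $s$, we can move all powers of
$\sigma_1$ to the right. There they cancel, because the exponent sum is zero.

Let $x$ be fixed by $K$. Then $sx\neq x$, and we orient the line so that
$sx>x$. By Dehornoy's theorem, each $g\in G$ is $\sigma$-positive, lies in
$K$, or has a $\sigma$-positive inverse. Accordingly $gx>x$, $gx=x$ or $gx<x$.
By Lemma~\ref{fix}(a) the same is true of the point $0$ under $\theta_r$. Now
apply Remark~\ref{rem}(2) to $G$.
\end{proof}

\begin{cor}\label{nest}
(a) Thurston's action of $B_n$ is semiconjugate to $\theta_n$.

(b) For $r\geqslant3$ there is a monotone map $\kappa\colon(0,1)\to\R$ with
$\kappa\circ\theta_{r+1}(g)=\theta_r(g)\circ\kappa$ for all $g\in B_r$. In
particular, $\Fix\theta_{r+1}(B_r')=\Z$.
\end{cor}

\begin{proof}
Both parts follow from Lemma~\ref{recog}(i). In (a), the group $B_{n-1}$ fixes
a geodesic which runs into the last puncture, while $z$ fixes no geodesic. In
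(b), the group $B_r$ has no fixed point in $(0,1)$. But $B_{r-1}$ commutes
with $\sigma_r$, so it fixes the fractional part of
$\theta_{r+1}(\sigma_r)(0)$. The last assertion holds because
$\theta_r(B_r')$ has no fixed point.
\end{proof}

\section{Determining the type of an ordering}

Let $B_n$, with $n\geqslant5$, act on the line without fixed point. We shall
study the largest $r$ for which $B_r'$ has a fixed point. A \emph{gap} of a
closed subset of the line is a component of its complement.

\begin{prop}\label{three}
The subgroup $B_3'$ has a fixed point.
\end{prop}

\begin{proof}
Suppose that it has none. Then $B_5$ has none, so we may assume that $n=5$.
The homomorphism $g\mapsto g\sigma_4^{-e(g)}$ defines a second action of
$B_3$, which agrees with the given one on $B_3'$. In the second action
$\sigma_1$ has a fixed point, by Remark~\ref{rem}(3). So
Lemma~\ref{recog}(i) provides a comparison map $\phi$ for $B_3$.

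Apply Lemma~\ref{shift} to $\phi$ and the given action. We find
$\nu(\sigma_4)=m$, $\nu(T_3)=1+6m$ and $P:=\nu(z)\neq0$. Equation \eqref{rel}
gives $2\nu(T_4)-P=1+4m$. Hence the braid $w=T_4^2z\inv\sigma_1^{-4}$ sends
$\phi\inv(j)$ to $\phi\inv(j+1)$ for every $j\in\Z$. Note that $w$ commutes
with $\sigma_1$ and $\sigma_3$.

Put $\sigma_5=\delta\sigma_4\delta\inv$. Conjugation by $\delta$ permutes
$\sigma_1,\dots,\sigma_5$ cyclically, and two of these elements commute unless
their indices are adjacent modulo $5$. Let $F_i$ be the fixed point set of
$\sigma_i^Pz^{-m}$, so that $\delta F_i=F_{i+1}$. For $i=1,2$ we have
$$\phi\circ\sigma_i^Pz^{-m}=\theta_3(\sigma_i)^P\circ\phi .$$
A homeomorphism which preserves a fibre fixes its end points. Therefore
Lemma~\ref{fix}(a) gives $\phi(F_1)=\Z$, and $\phi(F_2)=a+\Z$ for some
$a\notin\Z$.

Let $\mathcal G$ be the set of gaps of $F_2$ which meet $F_1$. Each of them is
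bounded and contains exactly one fibre $\phi\inv(j)$ with $j\in\Z$. So
$\mathcal G$ is ordered like $\Z$, and consists of $|P|$ orbits under $z$. In
the same way, the gaps of $F_1$ which meet $F_2$ form $|P|$ orbits. Applying
$\delta$, we see that the set $\mathcal G^*$ of gaps of $F_2$ which meet $F_3$
also consists of $|P|$ orbits.

The set $F_1\cap F_3$ is nonempty by Remark~\ref{rem}(4), and it is invariant
under $w$. So it meets $\phi\inv(j)$ for every integer $j$. This shows that
$\mathcal G\subset\mathcal G^*$, and counting orbits gives
$\mathcal G=\mathcal G^*$.

Now $\sigma_4$ preserves $F_1$ and $F_2$, and hence $\mathcal G$. Similarly
$\sigma_5$ preserves $F_2$ and $F_3$, and hence $\mathcal G^*$. So
$\langle\sigma_4,\sigma_5\rangle$ acts on $\mathcal G\cong\Z$ by translations.
Its commutator subgroup preserves each interval in $\mathcal G$, and fixes the
end points. That subgroup is conjugate to $B_3'$, a contradiction.
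\end{proof}

\begin{prop}\label{cone}
Suppose that $3\leqslant r\leqslant n-2$, that $B_r'$ has a fixed point, and
that $B_{r+1}'$ has none. Then $r=n-2$, and the action is of cone type.
\end{prop}

\begin{proof}
Lemma~\ref{recog}(ii) gives a comparison map $\phi$ for $B_{r+1}$. Let $m$ and
$\nu$ be as in Lemma~\ref{shift}, and put
$$J_i=\phi\inv\bigl((i,i+1)\bigr)\quad(i\in\Z),\qquad
p=\nu(T_{r+2})-m\,e(T_{r+2}),\qquad s=\sigma_{r+1}.$$
By Corollary~\ref{nest}(b), the group $B_r'$ has no fixed point in $J_i$, and
it preserves the fibres over the integers. So each $J_i$ is a gap of
$\Fix B_r'$.

For a braid $g$ commuting with $\sigma_1$, write $\hat g=g\sigma_1^{-e(g)}$.
This defines a homomorphism on the centraliser of $\sigma_1$. We have
\begin{equation}\label{moves}
\sigma_1J_i=J_{i+m},\quad \hat T_rJ_i=J_i,\quad
\hat T_{r+1}J_i=J_{i+1},\quad \hat T_{r+2}J_i=J_{i+p}.
\end{equation}

\smallskip\noindent
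{\bf Claim 1.} {\it After adding an integer to $\phi$, we have
$\hat sJ_0=J_0$ and $\hat sJ_1=J_{p-1}$. In particular $p\geqslant2$.}
\smallskip

The commutator subgroup of $\langle\sigma_r,s\rangle$ is conjugate to $B_3'$,
so it has a fixed point. It contains $s\sigma_r\inv$, and it is normalised by
$\hat\sigma_r$. By Remarks~\ref{rem}(3) and (4), some point $x$ is therefore
fixed by both $\hat\sigma_r$ and $\hat s$. Then $\phi(x)$ is fixed by
$\theta_{r+1}(\sigma_r\sigma_1\inv)$, so it is not an integer, by
Lemma~\ref{fix}(a). We may assume that $x\in J_0$.

Since $\hat s$ normalises $B_r'$, it permutes the gaps of $\Fix B_r'$. Hence
$\hat sJ_0=J_0$. By \eqref{rel},
$$\hat s\,\hat T_{r+1}\,\hat s=\hat T_{r+2}\,\hat T_r\,\hat T_{r+1}\inv .$$
Applying both sides to $J_0$ and using \eqref{moves} gives
$\hat sJ_1=J_{p-1}$. As $\hat s$ is increasing, $p-1>0$. This proves Claim 1.

The group $C=\langle\sigma_1,T_{r+2},\dots,T_n\rangle$ is abelian and commutes
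with $s$. There is a homomorphism $q\colon C\to\Z$ such that
$wJ_i=J_{i+q(w)}$ for all $i$.

\smallskip\noindent
{\bf Claim 2.} {\it The integer $q(w)$ is divisible by $p$ for every
$w\in C$.}
\smallskip

Suppose not. Multiplying by a power of $\hat T_{r+2}$, we find $w\in C$ with
$1\leqslant q(w)\leqslant p-1$. Since $w$ commutes with $\hat s$, the interval
$J_{q(w)}$ is preserved by $\hat s$. Ordering the gaps from left to right, we
obtain
$$J_{q(w)}=\hat sJ_{q(w)}\geqslant\hat sJ_1=J_{p-1}\geqslant J_{q(w)} .$$
Equality holds throughout, so $q(w)=1$ and $p=2$.

We exclude this last case by a parity argument. Conjugating by powers of $w$
shows that $\hat s$ preserves every $J_i$, so $sJ_i=J_{i+m}$. With $\kappa$ as
in Corollary~\ref{nest}(b), define $\lambda\colon\bigcup_iJ_i\to\R$ by
$\lambda(x)=\kappa(\phi(x)-i)$ for $x\in J_i$. Then
$$\lambda\circ g=\theta_r(g)\circ\lambda\quad(g\in B_r),\qquad
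\lambda\circ T_l=\lambda\quad(r+1\leqslant l\leqslant n).$$
In particular $\lambda\circ T_r=\lambda+1$, and
$\lambda\circ w=\theta_r(\sigma_1)^j\circ\lambda$ for some $j$.

On $J_i$, the maps $\lambda$ and $\lambda\circ s$ are $B_r'$-equivariant and
monotone in the same direction. By Lemma~\ref{unique} there is an integer
$a_i$ with $\lambda\circ s=\lambda+a_i$ on $J_i$. Evaluating
$\lambda\circ sw=\lambda\circ ws$ on $J_i$ gives $a_{i+1}=a_i$. So
$\lambda\circ s=\lambda+a$ for a single integer $a$. Composing $\lambda$ with
the two sides of \eqref{rel} now yields $\lambda+2a=\lambda+1$, which is
impossible. This proves Claim 2.

\smallskip
Suppose that $n\geqslant r+3$. On the centraliser of $B_{r+1}$ in $B_n$,
consider the homomorphism $\nu-me$. It takes the value $1$ on $T_{r+1}$ and
the value $p$ on $T_{r+2}$. It vanishes on $\sigma_{r+2}$, by
Remark~\ref{rem}(3) and Lemma~\ref{shift}. By \eqref{rel}, with $r+1$ in place
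of $r$, its value on $T_{r+3}$ is $2p-1$. Thus $q(\hat T_{r+3})=2p-1$, which
contradicts Claim 2 because $p\geqslant2$. Therefore $n=r+2$.

Finally, Claim 2 with $w=\sigma_1$ gives $m=kp$ for an integer $k$. Then
$\nu(z)=p+mn(n-1)=pN_k$. So $\phi$ satisfies Definition~\ref{types}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $r\leqslant n$ be maximal such that $B_r'$ has a fixed point. By
Proposition~\ref{three}, $r\geqslant3$. If $r=n$, a fixed point of $B_n'$
induces the partial ordering by exponent sum or its reverse. The action is
then of abelian type, by Remark~\ref{rem}(2). If $r=n-1$, it is of cusp type,
by Lemmas~\ref{recog}(ii) and \ref{shift}. Otherwise $r=n-2$ and it is of cone
type, by Proposition~\ref{cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Under $\theta_n$, both $\sigma_1$ and $T_{n-1}$ have fixed points. Under
$\theta_{n-1}$, the first has a fixed point and the second is the unit
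translation. The formulae now follow from Definition~\ref{types}. The function
$k\mapsto k/N_k$ is injective and omits the value $\frac1{n(n-1)}$. So
$\tau(\sigma_1)$ detects the abelian type and otherwise determines $k$. Then
$\tau(T_{n-1})$ determines $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Only finite $p$ needs an argument. By Lemma~\ref{fix}(b), the action $\rho_p$
has $\tau(\sigma_1)=0$, so it has type $(p',0)$ for some $p'\leqslant\infty$.
Then $1/p'=\tau(T_{n-1})\equiv\pm1/p\pmod1$. Both $1/p$ and $1/p'$ lie in
$[0,\frac12]$, so $p'=p$. By Definition~\ref{types}(c), precomposition with
$\mu_k$ turns any action of type $(p,0)$ into one of type $(p,k)$. Orderings
of each type exist by Remarks~\ref{rem}(1), (3) and part (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ord}]
Part (a) follows from the proof of Theorem~\ref{main}(a), the uniqueness of
the type, and Remark~\ref{rem}(4). For (c), suppose that $<$ has type
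$(\infty,k)$, and let $x$ be the point inducing it in the dynamical
realisation. By Corollary~\ref{nest}(a), there is a monotone equivariant map
$\phi$ from this realisation to Thurston's action precomposed with $\mu_k$.
Then $<$ or its reverse refines the partial ordering induced by $\phi(x)$.
Conversely, such a refinement has the same function $\tau$ as
$\rho_{\infty,k}$, and hence the same type. Part (b) is proved in the same
way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
The condition is sufficient because integer translations commute with
$\rho_{p,k}$. Conversely, suppose that the partial orderings agree. By
Remark~\ref{rem}(2), there is a non-decreasing equivariant map sending $x$ to
$x'$. Hence $(p,k)=(p',k')$, by Theorem~\ref{main}. The map is then an integer
translation, by Lemma~\ref{unique}.
\end{proof}

\section{Deforming the actions of cone type}

We fix $n\geqslant5$ and a finite $p$, and write $\rho=\rho_p$. The group
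$\Gamma$ is now cocompact. Let $G$ be the group of homeomorphisms of $S^1$
induced by braids. It contains $\Gamma$ as a normal subgroup.

A \emph{vertex} is a point $v\in\bH$ with nontrivial stabiliser $\Gamma_v$,
and a \emph{segment} is an oriented geodesic arc joining two distinct
vertices. The group $G$ acts on vertices by $\Gamma_{hv}=h\Gamma_vh\inv$, and
this agrees with the action of the lifts $\tilde g$. It acts on segments and
on complete geodesics through their end points, and it preserves crossing of
complete geodesics. There are only countably many segments, so we may assume
that none of them contains $\tilde b$. We fix one segment $A$, with end points
$v$ and $v'$.

We shall alter $\rho$ on infinitely many disjoint arcs of the circle. These
are supplied by the following lemma, whose proof is in the spirit of the
sparseness of simple geodesics \cite{BS}.

\begin{lemma}\label{wander}
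For every compact set $K\subset\bH$ there is an open arc $I\subset S^1$ such
that the arcs $hI$, indexed by those $h\in G$ for which $hA$ meets $K$, are
pairwise disjoint.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a torsion-free characteristic subgroup of finite index in
$\Gamma$. It is normal in $G$. We proceed in four steps.

(1) Call a geodesic $\ell$ \emph{filling} if the elements $\gamma\in\Gamma_0$
for which $\gamma\ell$ crosses $\ell$ generate $\Gamma_0$. This is an open
condition, since $\Gamma_0$ is finitely generated. A geodesic $\ell$ whose
$\Gamma_0$-orbit is dense in the space of geodesics is filling. Indeed, given
$\gamma$, some $\gamma'\ell$ crosses both $\ell$ and $\gamma\ell$, and
$\gamma=\gamma'\cdot\gamma'^{-1}\gamma$. By ergodicity of the geodesic flow,
there is a dense set of $x\in S^1$ such that every geodesic ending at $x$ has
dense orbit. Choosing such an $x$ in a given open arc $U$, and using
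compactness of $S^1\setminus U$, we obtain:
\begin{itemize}
\item[$(*)$] Every open arc $U$ contains the closure of an open arc $U'$ such
that all geodesics from $\overline{U'}$ to $S^1\setminus U$ are filling.
\end{itemize}

(2) Let $\mathcal S$ be the graph whose nodes are the lifts of the simple
closed geodesics of $\bH/\Gamma_0$, two of them being adjacent if they cross.
The group $G$ acts on $\mathcal S$. The graph is connected, because the lifts
of a curve system cutting the surface into disks form a connected set which
meets every geodesic. Write $d$ for its path metric.

Choose a finite connected subgraph $\mathcal A$ whose set of end points $F$
contains a $\Gamma_v$-orbit and a $\Gamma_{v'}$-orbit, and such that $K$ lies
in the interior of the convex hull of $F$. For every $h\in G$, the set $hF$
contains orbits of $\Gamma_{hv}$ and $\Gamma_{hv'}$. So its convex hull
contains $hv$ and $hv'$, and hence $hA$.

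If $hA$ meets $K$, then a geodesic of $h\mathcal A$ meets a geodesic of
$\mathcal A$. For otherwise the unions of these two families would be disjoint
connected sets. Then $hF$ would lie in a closed arc between consecutive points
of $F$, and its convex hull would miss $K$.

Fix $\alpha\in\mathcal A$. By the preceding paragraph there is a number $D$
such that, whenever $hA$ and $h'A$ both meet $K$, the element $h\inv h'$ lies
in the symmetric set
$$E=\{h\in G\mid d(\alpha,h\alpha)\leqslant D\}.$$
It suffices to find $I$ with $hI\cap I=\emptyset$ for all
$h\in E\setminus\{1\}$.

(3) There is an open arc $U$ which contains no end point of any geodesic of
$\mathcal S$ within distance $D$ of $\alpha$. We prove this by induction on
the distance, the case of distance $0$ being clear. Suppose that $U$ works for
distance $j$. A geodesic at distance $j+1$ crosses one with both ends outside
$U$, so it has at least one end outside $U$. Being simple, it is not filling,
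so it has no end in the arc $U'$ of $(*)$. Thus $U'$ works for distance $j+1$.

(4) Take $U$ as in (3) and $U'$ as in $(*)$. Put $Z=S^1\setminus U$, and let
$V$ be an open arc with $\overline V\subset U'$. We claim that only finitely
many $h\in E$ satisfy $hV\cap V\neq\emptyset$.

Let $\epsilon>0$ be smaller than the length of $U'$, the distance from $V$ to
$S^1\setminus U'$, and the distance between the ends of $\alpha$. For
$h\in E$, the arc $hZ$ contains both ends of $\alpha$, so it has length at
least $\epsilon$. If $hV$ meets $V$ and $hU'$ is shorter than $\epsilon$, then
$hU'\subset U'$, and so $h\inv U'$ is longer than $\epsilon$. Since $E$ is
symmetric, it is enough to show that there are only finitely many $h\in G$ for
which $hU'$ and $hZ$ both have length at least $\epsilon$.

By $(*)$ and compactness, we can cut $\overline{U'}$ and $Z$ into finitely
many closed arcs with the following property. For each pair
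$X\subset\overline{U'}$, $Y\subset Z$ of these arcs, there is a finite
generating set $S_{XY}$ of $\Gamma_0$ such that $\gamma X$ and $\gamma Y$ lie
in different components of $S^1\setminus(X\cup Y)$ for all $\gamma\in S_{XY}$.
There is an $\epsilon'>0$ such that each $h$ under consideration has a pair
$X,Y$ with $hX$ and $hY$ of length at least $\epsilon'$. For
$\gamma\in S_{XY}$, the element $h\gamma h\inv\in\Gamma_0$ sends $hX$ and $hY$
into different components of $S^1\setminus(hX\cup hY)$. It thus sends two arcs
of length at least $\epsilon'$ to sets at distance at least $\epsilon'$ from
each other.

Only finitely many elements of $\Gamma_0$ can do this, because all but
finitely many elements of a Fuchsian group map the complement of an arc
shorter than $\epsilon'$ into an arc shorter than $\epsilon'$. So there are
only finitely many possibilities for the automorphism of $\Gamma_0$ induced by
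$h$. This automorphism determines $h$ on the dense set of attracting fixed
points. The claim follows.

Finally, the fixed point set of a nontrivial $h\in G$ has empty interior.
Otherwise its interior would contain the attracting point of some hyperbolic
$\gamma\in\Gamma$. The M\"obius transformations $\gamma$ and $h\gamma h\inv$
would agree near that point, and hence be equal. Then $\Fix h$ would be
$\gamma$-invariant, and therefore all of $S^1$. So some point of $V$ is moved
by each of the finitely many nontrivial elements in the claim. A small enough
neighbourhood of this point is the required arc $I$.
\end{proof}

For a braid $g$ and a segment $Q$, the path $\tilde g(Q)$ and the segment $gQ$
have the same end points, and both avoid $\tilde b$. Let $W(g,Q)\in\Z$ be the
winding number about $\tilde b$ of the loop which follows $\tilde g(Q)$ and
returns along $gQ$. It is unchanged by isotopies which fix $b$ and the cone
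points.

\begin{lemma}\label{wind}
(a) We have $W(gg',Q)=W(g,g'Q)+W(g',Q)$ and $W(z,Q)=0$.

(b) For each $g$ there is a compact set which meets every $Q$ with
$W(g,Q)\neq0$.

(c) There is a braid $u\in\ker\rho$ with $W(u,A)=\pm1$.
\end{lemma}

\begin{proof}
(a) The loop defining $W(gg',Q)$ is the sum of the loop defining $W(g,g'Q)$
and the image under $\tilde g$ of the loop defining $W(g',Q)$. The map
$\tilde g$ preserves winding numbers about $\tilde b$. The braid $z$ is
isotopic to the identity by an isotopy which rotates the cap about $b$.

(b) Since $\tilde g$ is bi-Lipschitz, the Hausdorff distance between
$\tilde g(Q)$ and $gQ$ is at most a constant $c$ depending only on $\tilde g$.
If $Q$ is far enough from $\tilde b$, the loop therefore lies in a convex set
which avoids $\tilde b$, namely the $c$-neighbourhood of $gQ$.

(c) Take a loop $\omega$ in $\bH$, based at $\tilde b$ and avoiding all
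vertices, with winding number $1$ about $v$ and $0$ about $v'$. Let $u$ be a
braid which pushes $b$ along the projection of $\omega$. The pushing isotopy
lifts to a $\Gamma$-equivariant isotopy $\eta_t$ from the identity to
$\tilde u$, which fixes all vertices and has $\eta_t(\tilde b)=\omega(t)$. So
$u$ acts trivially on $S^1$. After multiplying $u$ by a power of $z$, which
does not affect $W$, we have $\rho(u)=1$.

In the disk model, consider the total change of argument along $\eta_t(A)$, as
seen from $\omega(t)$. As a function of $t$, it is a continuous branch of
$\arg(v'-\omega(t))-\arg(v-\omega(t))$. Its values at $t=0$ and $t=1$ thus
differ by $\pm2\pi$, which means that $W(u,A)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Choose $L\geqslant3$ such that $z$ and $u$ have length at most $L$ in the
letters $\sigma_i^{\pm1}$, and call braids of length at most $L$ \emph{short}.
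By Lemma~\ref{wind}(b), there is a compact set $K\supset A$ which meets every
segment $Q$ with $W(g,Q)\neq0$ for some short $g$. Let $I$ be the arc given by
Lemma~\ref{wander}.

Choose a flow $f^t$ on $S^1$ which is the identity outside $I$, and which has
no fixed point in $I$ for $t\neq0$. For $h\in G$, let $f_h^t$ be the flow on
$\R$ which lifts $hf^th\inv$. For short $g$ we put
\begin{equation}\label{deform}
\rho^t(g)=\rho(g)\circ\prod_{h\in G}f_h^{\,t\,W(g,hA)} .
\end{equation}
The nontrivial factors are supported above pairwise disjoint arcs $hI$. So the
product is a homeomorphism commuting with the unit translation. It depends
continuously on $t$ in the uniform topology, since only finitely many of these
arcs exceed any given length.

Suppose that $g$, $g'$ and $gg'$ are short. Since
$\rho(g')\inv f^t_{g'h}\,\rho(g')=f_h^t$, we have
$$\rho^t(g)\rho^t(g')=\rho(gg')\circ\prod_hf_h^{\,t\,W(g,g'hA)}\circ
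\prod_hf_h^{\,t\,W(g',hA)} .$$
By Lemma~\ref{wind}(a), $W(g,g'hA)=W(gg',hA)-W(g',hA)$. Hence both products
involve only elements $h$ for which $hA$ meets $K$. They can therefore be
multiplied factor by factor, and the result is $\rho^t(gg')$.

It follows that the homeomorphisms $\rho^t(\sigma_i)$ satisfy the braid
relations. They define an action $\rho^t$ of $B_n$, which is given by
\eqref{deform} on all short braids. In particular, $\rho^t(z)$ is the unit
translation. Also, for $t\neq0$, the map $\rho^t(u)$ has no fixed point above
$I$, where it agrees with $f_1^{\pm t}$.

Let $\tau_t$ be the translation number of $\rho^t$. The functions
$\tau_t(\sigma_1)$ and $\tau_t(T_{n-1})$ are continuous in $t$, and by
Theorem~\ref{main} they take only countably many values. So they are constant,
and every $\rho^t$ has type $(p,0)$.

By minimality there are braids $g_1,\dots,g_M$ such that the images of $I$
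under the $\rho(g_j)$ cover the circle. For some small $t_0>0$, the same is
true of the $\rho^{t_0}(g_j)$. The elements $g_jug_j\inv$ of $\ker\rho$ then
have no common fixed point under $\rho^{t_0}$. Hence the orbit of $0$ under
$\rho^{t_0}(\ker\rho)$ is unbounded above, and some $\beta\in\ker\rho$
satisfies $\rho^{t_0}(\beta)(0)>1$. We have $\tau_0(\beta)=0$ and
$\tau_{t_0}(\beta)\geqslant1$, so $\tau_t(\beta)$ takes every value in
$[0,1]$.

The action $\rho^t\circ\mu_k$ has type $(p,k)$, and in it $\beta$ has
translation number $(\tau_t(\beta)+k\,e(\beta))/N_k$. These numbers cover a
nondegenerate interval. By Remarks~\ref{rem}(1) and (3), each of them is
attained by a left ordering of type $(p,k)$.
\end{proof}

\end{document}
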